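# The complete intersection theorem for two families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cross-$t$-intersecting families $\mathcal F,\mathcal G\subseteq\binom{[n]}k$ satisfy $|\mathcal F||\mathcal G|\le \mathrm{AK}(n,k,t)^2$ for all $n,k,t$, where $\mathrm{AK}(n,k,t)$ is the Ahlswede–Khachatrian bound for one family. We also determine the cases of equality. This proves Hirschorn's conjecture for equal uniformities, and it implies the corresponding conjecture for product measures.

For unequal uniformities, Hirschorn's conjecture is known to be false. We show that it becomes true for all parameters when the product of the densities is replaced by the product of their odds. We also show that the original conjecture always holds up to a factor $e^2$, and holds exactly in a wide range.

## 1. Introduction

Throughout, $n,a,b,t$ are integers with
$$1\le t\le\min(a,b),\qquad t':=n-a-b+t\ge1 .$$
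(If $t'\le0$, every $a$-set and every $b$-set share at least $t$ points.) A *pair* means two families $\mathcal F\subseteq\binom{[n]}a$ and $\mathcal G\subseteq\binom{[n]}b$ that are *cross-$t$-intersecting*: $|A\cap B|\ge t$ for all $A\in\mathcal F$ and $B\in\mathcal G$. We always write
$$f=|\mathcal F|\Big/\binom na,\qquad g=|\mathcal G|\Big/\binom nb$$
for their densities. A *Hirschorn pair* is a pair of the form
$$\mathcal F=\{A:|A\cap S|\ge i\},\qquad \mathcal G=\{B:|B\cap S|\ge j\},\qquad i+j=|S|+t,$$
where $S\subseteq[n]$ and the *thresholds* $i,j$ are integers. Let $N$ be the maximum of $|\mathcal F||\mathcal G|$ over all pairs, and let $\widehat N$ be the maximum over Hirschorn pairs. Hirschorn [9] conjectured that $N=\widehat N$.

The model for this conjecture is the complete intersection theorem of Ahlswede and Khachatrian [1]. For $n>2k-t$, it says that the largest $t$-intersecting family in $\binom{[n]}k$ has size
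$$\mathrm{AK}(n,k,t):=\max_{0\le r\le k-t}|\mathcal A_r|,\qquad \mathcal A_r=\Big\{A\in\binom{[n]}k:|A\cap[t+2r]|\ge t+r\Big\}.$$
For $t\ge2$, the maximum is attained by $\mathcal A_r$ when
$$\frac r{t+2r-1}\le\frac{k-t+1}n\le\frac{r+1}{t+2r+1}.\tag{1}$$

### Previous results

Most exact results for two families concern the range in which the star $\mathcal A_0$ is optimal. Pyber [14] and Matsumoto and Tokushige [13] treated $t=1$. Tokushige [16] conjectured that $N=\binom{n-t}{k-t}^2$ for $a=b=k$ and $n\ge(t+1)(k-t+1)$. After work of Borg [4] and of Frankl, Lee, Siggers and Tokushige [8], this was proved by Zhang and Wu [19] for $t\ge3$ and by Tanaka and Tokushige [15] for $t=2$. The version with $\max(a,b)=k$ was completed by Bao, Ji and Xiang [3]; see also [2]. For the measure version in the star range, see Wu and Feng [17].

Much less was known beyond this range. Lee, Siggers and Tokushige [11, 12] studied the conjectured two-family version of the Ahlswede–Khachatrian theorem for product measures. They proved it for each fixed $r$ when $t$ is sufficiently large in terms of $r$. For general parameters, Bulgakov, Kozachinskiy and Vyalyi [5] proved that $N\le n^2\widehat N$. They also found counterexamples to Hirschorn's conjecture with $a\ne b$, and asked whether it nevertheless holds exactly in a wide range.

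### New results

Our main theorem solves the problem for equal uniformities.

**Theorem 1.** *Let $1\le t\le k$ and $n>2k-t$. If $\mathcal F,\mathcal G\subseteq\binom{[n]}k$ are cross-$t$-intersecting, then*
$$|\mathcal F||\mathcal G|\le \mathrm{AK}(n,k,t)^2 .$$
*Unless $(n,t)=(2k,1)$, equality holds if and only if $\mathcal F=\mathcal G$ and this family is, up to a permutation of $[n]$, a largest family among the $\mathcal A_r$.*

We deduce this from a corrected form of Hirschorn's conjecture, valid for all parameters.

**Theorem 2.** *For all $n,a,b,t$, the maximum of*
$$\frac f{1-f}\cdot\frac g{1-g}\tag{2}$$
*over pairs of nonempty families is attained by a Hirschorn pair. If $t,t'\ge2$, every maximizer is a Hirschorn pair.*

For the ordinary product with arbitrary uniformities, we remove the polynomial loss in [5] and answer the question raised there.

**Theorem 3.**

(a) *For all $n,a,b,t$ we have $N\le e^2\widehat N$.*

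(b) *If $t,t'\ge3$ and $\widehat N<e^{-8}\binom na\binom nb$, then $N=\widehat N$, and only Hirschorn pairs attain $N$. These hypotheses hold whenever*
$$t\,(n-a-b+t)>4n .$$

For example, Hirschorn's conjecture is true if $a+b\le n$ and $t>2\sqrt n$, or if $a+b\le n/2$ and $t\ge8$. Some hypothesis in (b) is necessary, by the counterexamples in [5].

Theorem 1 also settles the conjecture studied in [11, 12]. For $\mathcal F\subseteq2^{[n]}$, let $\mu_p(\mathcal F)=\sum_{A\in\mathcal F}p^{|A|}(1-p)^{n-|A|}$. Put $W_r(p)=\mathbb P(\mathrm{Bin}(t+2r,p)\ge t+r)$.

**Corollary 4.** *Let $t\ge2$.*

(a) *If $\frac r{t+2r-1}\le p\le\frac{r+1}{t+2r+1}$ for an integer $r\ge0$, and $\mathcal F,\mathcal G\subseteq2^{[n]}$ are cross-$t$-intersecting, then $\mu_p(\mathcal F)\mu_p(\mathcal G)\le W_r(p)^2$.*

(b) *Let $q\ge3$ and $r=\lfloor (t-1)/(q-2)\rfloor$. If every word of $\mathcal F\subseteq[q]^n$ agrees with every word of $\mathcal G\subseteq[q]^n$ in at least $t$ positions, then $|\mathcal F||\mathcal G|\le\big(q^nW_r(1/q)\big)^2$.*

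*Both bounds are attained when $n\ge t+2r$.*

### The method

We maximize $(f+c)(g+c)$ for a suitable $c\ge0$, and consider the first and last positions at which a shifted optimal pair fails to be symmetric. At each of them, a local modification shows that the degrees drop by a definite amount. The modifications and the use of complementation come from the generating set method of [1], which was used for two families in [19]. For $t=1$, Xiang and Zhang [18] compare such modifications for more general objectives, including $(f+c)(g+c)$.

The new step is global. If the two positions differ, the two drops force a large covariance between $\mathcal F$ and a linear function. We choose $c$ so that the optimal pair ties with the trivial pair consisting of a full and an empty family. Summing over all Hirschorn pairs on one set $S$ then gives exactly the opposite inequality. This proves Theorem 2. A separate one-dimensional argument shows that the two thresholds coincide when $a=b$.

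The proof does not use the upper bound of [1], which is the case $\mathcal F=\mathcal G$ of Theorem 1.

## 2. Preliminaries

Put $\tau=t-1$ and $\tau'=t'-1$. We write $A-y+x$ for $(A\setminus\{y\})\cup\{x\}$.

**Shifting.** The shift $S_{xy}$ replaces each member $A$ of a family with $y\in A$ and $x\notin A$ by $A-y+x$, unless that set is already in the family. A family is *shifted* if it is fixed by every $S_{xy}$ with $x<y$. Applying a shift to both families of a pair gives a pair with the same sizes, and finitely many shifts make both families shifted [8, Section 2].

**Duality.** We have $|\bar A\cap\bar B|=|A\cap B|+n-a-b$. Thus complementing all sets and reversing the order of $[n]$ turns a pair into a pair with parameters $(n,n-a,n-b,t')$. This operation exchanges $t$ and $t'$. It preserves densities, shiftedness and the property of being a Hirschorn pair.

**Lemma 5.** *Every pair satisfies $f+g\le1$. The inequality is strict if both families are nonempty and $(t,t')\ne(1,1)$.*

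*Proof.* Join an $a$-set $A$ to a $b$-set $B$ if $|A\cap B|\le\tau$. This bipartite graph is biregular and has edges. A fraction $f$ of its edges meet $\mathcal F$, a fraction $g$ meet $\mathcal G$, and no edge meets both. Hence $f+g\le1$. If equality holds, then $\mathcal F$ together with $\binom{[n]}b\setminus\mathcal G$ is a union of components.

It remains to show that the graph is connected when $(t,t')\ne(1,1)$. By duality assume $\tau'\ge1$, so that $b-\tau\le n-a-1$. Any two $a$-sets $A,A'$ with $|A\cup A'|=a+1$ then have a common neighbour: take $\tau$ points of $A$ and $b-\tau$ points outside $A\cup A'$. Connectivity follows. ∎

The next lemma is needed only for the uniqueness statements. Its proof follows the argument used for the families $\mathcal A_r$ in [1, 8].

**Lemma 6.** *Suppose that a shift turns $(\mathcal F,\mathcal G)$ into a Hirschorn pair of nonempty families on a set $S$. Assume that $t'\ge2$, and that $t\ge2$ or $|S|=1$. Then $(\mathcal F,\mathcal G)$ is the image of this Hirschorn pair under a permutation of $[n]$.*

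*Proof.* Let the shift be $S_{xy}$, let $s=|S|$, and let $i,j$ be the thresholds. Say that a family *splits* an orbit $\{A_0+x,A_0+y\}$ of the transposition $(x\,y)$ if it contains exactly one of the two sets. The shift selects $A_0+x$ in every split orbit and changes nothing else. We may assume that one of the families splits some orbit. This forces $x\in S$ and $y\notin S$.

The orbits split by $\mathcal F$ correspond to the $(a-1)$-sets $A_0\subseteq[n]\setminus\{x,y\}$ with $|A_0\cap S|=i-1$. Colour $A_0$ with the element $z\in\{x,y\}$ for which $A_0+z\in\mathcal F$. Define and colour sets $B_0$ for $\mathcal G$ in the same way.

Encode $A_0$ by the two sets $(S-x)\setminus A_0$ and $A_0\setminus S$, of sizes $s-i$ and $a-i$. Encode $B_0$ likewise. The two coordinates of the code lie in ground sets of sizes
$$s-1=(s-i)+(s-j)+\tau,\qquad n-s-1=(a-i)+(b-j)+\tau'.$$
Join $A_0$ to $B_0$ if their codes are disjoint in both coordinates. Then $|A_0\cap B_0|=\tau$, so adjacent sets have the same colour.

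Every vertex has a neighbour. Two vertices on the same side whose codes differ by exchanging one point in one coordinate have a common neighbour, because the relevant ground set has a spare point. (If $s=1$, the first coordinate is constant.) So the graph is connected and only one colour occurs. Hence $(\mathcal F,\mathcal G)$ is the given Hirschorn pair or its image under $(x\,y)$. ∎

## 3. Walls

Let $c\ge0$. Call a pair *$c$-optimal* if its families are nonempty and it maximizes $(f+c)(g+c)$ among all pairs, including those with an empty family. Shifts and duality preserve $c$-optimality.

In this section $(\mathcal F,\mathcal G)$ is a shifted $c$-optimal pair. Call $w\in[n-1]$ a *wall* if at least one of the two families is not invariant under the transposition $(w\ \,w+1)$. Since $0<f<1$, there is a wall. Let $\ell$ be the smallest wall and $s$ the largest.

Let $\mathbf A$ and $\mathbf B$ be a uniformly random $a$-set and $b$-set. Put
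$$\phi_w=\mathbb P(\mathbf A\in\mathcal F,\ w\in\mathbf A),\qquad J_w=\phi_w-\phi_{w+1}.$$
Since $\mathcal F$ is shifted, $J_w$ is the density of the sets $A\in\mathcal F$ with $w\in A$, $w+1\notin A$ and $A-w+(w+1)\notin\mathcal F$. In particular, $J_w\ge0$.

**Lemma 7.** *We have*
$$J_s\ge(f+c)\frac{\tau'}{n-s},\qquad J_\ell\ge(f+c)\frac\tau\ell ,$$
*and the analogous inequalities hold for $\mathcal G$. If $\ell=s$, then $(\mathcal F,\mathcal G)$ is a Hirschorn pair.*

*Proof.* Put $m=s-1$. Call $X\subseteq[m]$ *pivotal* for $\mathcal F$ if some but not all $a$-sets $A$ with $A\cap[m]=X$ belong to $\mathcal F$. In this case $0<a-|X|<n-m$. Moreover, such an $A$ belongs to $\mathcal F$ if and only if $s\in A$, because $\mathcal F$ is shifted and is invariant under permutations of $\{s+1,\dots,n\}$. Define pivotal sets for $\mathcal G$ in the same way.

Since $s$ is a wall, one of the families, say $\mathcal F$, has a pivotal set. Let $u$ be its size and put $v=m+\tau-u$. Let $\mathcal P$ consist of all $a$-sets whose intersection with $[m]$ has size $u$ and is pivotal for $\mathcal F$. Let $\mathcal Q$ consist of all $b$-sets whose intersection with $[m]$ has size $v$ and is pivotal for $\mathcal G$. We claim that
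$$(\mathcal F\cup\mathcal P,\ \mathcal G\setminus\mathcal Q)\quad\text{and}\quad(\mathcal F\setminus\mathcal P,\ \mathcal G\cup\mathcal Q)\tag{3}$$
are both cross-$t$-intersecting.

By symmetry it suffices to treat the first. Suppose that $A\in\mathcal P\setminus\mathcal F$, $B\in\mathcal G$ and $|A\cap B|\le\tau$. We show that $B\in\mathcal Q$. Write $X=A\cap[m]$ and $Y=B\cap[m]$. We have $s\notin A$ and $A\setminus X\neq\emptyset$. For any $z\in A\setminus X$, the set $A'=A-z+s$ belongs to $\mathcal F$, so $|A'\cap B|\ge t$. This forces
$$s\in B,\qquad z\notin B,\qquad |A\cap B|=\tau,\qquad |A'\cap B|=t.$$
As $z$ was arbitrary, $|X\cap Y|=\tau$.

Now fix one such $z$. For every $w\notin A'\cup B$, the set $B-s+w$ meets $A'$ in only $\tau$ points, so it is not in $\mathcal G$. Since $\mathcal G$ is shifted, no such $w$ lies in $[m]$. Thus $X\cup Y=[m]$ and $|Y|=v$. Taking $w=z$ shows that $Y$ is pivotal. So $B\in\mathcal Q$, and the claim is proved.

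If $\mathcal Q$ were empty, the first pair in (3) would contradict optimality. So the densities $P$ of $\mathcal P$ and $Q$ of $\mathcal Q$ are both positive, and the two families now play symmetric roles. The proportion of $\mathcal P$ lying in $\mathcal F$ and the proportion of $\mathcal Q$ lying in $\mathcal G$ are
$$p=\frac{a-u}{n-m},\qquad q=\frac{b-v}{n-m},\qquad\text{and}\qquad 1-p-q=\frac{\tau'}{n-m}.$$
Put $F=(f+c)/P$ and $G=(g+c)/Q$. Comparing with the pairs in (3) gives $(F+1-p)(G-q)\le FG$ and $(F-p)(G+1-q)\le FG$. That is,
$$(1-p)G-qF\le(1-p)q,\qquad (1-q)F-pG\le p(1-q).$$
Multiply the first inequality by $p$ and the second by $1-p$, and add. We obtain
$$(1-p-q)F\le p(1-p).$$
Every member of $\mathcal P$ that contains $s$ but not $s+1$ is counted by $J_s$. Hence
$$J_s\ge P\,p(1-p)\frac{n-m}{n-s}\ge(f+c)\frac{\tau'}{n-s}.$$
The same argument applies to $\mathcal G$.

The dual pair has largest wall $n-\ell$, and its value of $J$ at that wall is our $J_\ell$. Applying the inequality just proved to the dual pair gives the bound on $J_\ell$.

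Finally, suppose that $\ell=s$. Then membership in either family is a nondecreasing function of the size of the intersection with $[s]$. The pivotal sets of sizes $u$ and $v$ show that the thresholds are $u+1$ and $v+1$. Their sum is $s+t$. ∎

Define
$$H=|\mathbf A\cap[s]|,\qquad K=|\mathbf B\cap[s]|,\qquad \Delta=s+\tau-\mathbb EH-\mathbb EK .$$
Since $\mathbb EH+\mathbb EK=s(a+b)/n$, we have
$$\Delta=\frac{\tau(n-s)+\tau's}{n}.\tag{4}$$
Write $\mathbf 1_{\mathcal F}$ and $\mathbf 1_{\mathcal G}$ for the indicators of the events $\mathbf A\in\mathcal F$ and $\mathbf B\in\mathcal G$.

**Lemma 8.** *If $\ell<s$, then*
$$\operatorname{Cov}(\mathbf 1_{\mathcal F},H)\ge(f+c)\Delta,\qquad \operatorname{Cov}(\mathbf 1_{\mathcal G},K)\ge(g+c)\Delta .$$

*Proof.* Since $\sum_w\phi_w=af$ and all $J_w$ are nonnegative,
$$\operatorname{Cov}(\mathbf 1_{\mathcal F},H)=\sum_{w\le s}\phi_w-\frac sn\sum_{w\le n}\phi_w=\frac1n\sum_{w\le s<w'}(\phi_w-\phi_{w'})\ge\frac{n-s}n\,(\ell J_\ell+sJ_s).$$
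Now apply Lemma 7 and (4). The proof for $\mathcal G$ is the same. ∎

## 4. Proof of Theorem 2

If $t=t'=1$, then (2) is at most $1$ by Lemma 5. The Hirschorn pair of two stars has $f+g=(a+b)/n=1$ and attains this value.

Assume now that $(t,t')\ne(1,1)$. By Lemma 5 we may define
$$c^*=\max\frac{fg}{1-f-g}>0,$$
where the maximum is over pairs of nonempty families. Then every pair, including those with an empty family, satisfies
$$fg\le c^*(1-f-g),\qquad\text{equivalently}\qquad (f+c^*)(g+c^*)\le c^*(1+c^*).\tag{5}$$
The reciprocal of (2) is $1+(1-f-g)/(fg)$. So the maximizers of (2) are exactly the $c^*$-optimal pairs. By shifting and repeated use of Lemma 6, Theorem 2 follows from the next proposition.

**Proposition 9.** *If $(t,t')\neq(1,1)$, every shifted $c^*$-optimal pair is a Hirschorn pair.*

*Proof.* Write $c=c^*$ and use the notation of Section 3. By Lemma 7, it suffices to derive a contradiction from $\ell<s$.

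For $1\le i\le s+\tau$, put
$$\alpha_i=\mathbb P(H\ge i),\qquad \beta_i=\mathbb P(K\ge s+t-i).$$
Then $\sum_i\alpha_i=\mathbb EH$ and $\sum_i\beta_i=\mathbb EK$, so
$$\sum_i(1-\alpha_i-\beta_i)=\Delta.\tag{6}$$
The numbers $\alpha_i,\beta_i$ are the densities of a Hirschorn pair. Hence (5) gives $\alpha_i\beta_i\le c(1-\alpha_i-\beta_i)$, which rearranges to
$$\frac{\alpha_i(1-\alpha_i)}{\alpha_i+c}\le1-\alpha_i-\beta_i.\tag{7}$$

Next, for every $\alpha\in[0,1]$,
$$\frac{\min(f,\alpha)-f\alpha}{f+c}\le\frac{\alpha(1-\alpha)}{\alpha+c},\tag{8}$$
with equality only if $\alpha\in\{0,f,1\}$. For $\alpha\le f$, this holds because $(1-x)/(x+c)$ is strictly decreasing in $x$. For $\alpha\ge f$, it holds because $x/(x+c)$ is strictly increasing.

Since $H=\sum_i\mathbf 1_{\{H\ge i\}}$, relations (6)–(8) give
$$\operatorname{Cov}(\mathbf 1_{\mathcal F},H)=\sum_i\big(\mathbb P(\mathbf A\in\mathcal F,\,H\ge i)-f\alpha_i\big)\le\sum_i\big(\min(f,\alpha_i)-f\alpha_i\big)\le(f+c)\Delta .$$
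By Lemma 8, equality holds throughout.

The variable $H$ is not constant, as $1\le a,s\le n-1$. Choose $i$ with $0<\alpha_i<1$. Equality for this term gives
$$f=\alpha_i=\mathbb P(\mathbf A\in\mathcal F,\,H\ge i),$$
so $\mathcal F=\{A:|A\cap[s]|\ge i\}$. By the same argument, membership in $\mathcal G$ depends only on $|B\cap[s]|$. Then $\ell$ is not a wall, a contradiction. ∎

**Remark.** Take $b=n-a$ and complement the members of $\mathcal G$. A pair then becomes two vertex sets at distance at least $t$ in the Johnson graph $J(n,a)$. Theorem 2 says that the ratio $(1-f-g)/(fg)$ is minimized by threshold families. For $t=2$, it determines the sparsest vertex separators of the Johnson graph in this sense. Compare the approximate isoperimetric inequality of Christofides, Ellis and Keevash [6].

## 5. Equal uniformities

**Proposition 10.** *Let $a=b=k$, $(t,t')\ne(1,1)$ and $c\ge0$. Every $c$-optimal Hirschorn pair has equal thresholds.*

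*Proof.* Suppose not. We may assume that $S=[m]$ and that the thresholds are $u$ and $v+1$, where
$$u\le v,\qquad u+v=m+\tau .$$
In this proof let $H=|\mathbf A\cap[m]|$ and $\pi_h=\mathbb P(H=h)$. Both families are nonempty, so neither is full. Hence $\pi_h>0$ for $u-1\le h\le v+1$. For these $h$, put
$$M_h=\frac{c+\mathbb P(H>h)}{\pi_h},\qquad \theta_h=\frac{M_h}{1+M_h}.$$
For $u-1\le h\le v$, put
$$\rho_h=\frac{\pi_{h+1}}{\pi_h}=\frac{(m-h)(k-h)}{(h+1)(n-m-k+h+1)} .$$
The numbers $\rho_h$ are positive and decreasing, and
$$M_h=\rho_h(1+M_{h+1}).\tag{9}$$
For integers $x,y\in[u,v]$, define
$$T(x,y)=\frac{1+\rho_{y-1}}{1+1/\rho_x}.$$
For every $M\ge0$ we have the identity
$$M-\rho_x\big(1+\rho_{y-1}(1+M)\big)=(1+M)(1+\rho_x)\Big(\frac M{1+M}-T(x,y)\Big).\tag{10}$$

**Step 1: $M_u\le M_v$ and $\theta_v\le T(v,u)$.**

Let $\Phi(h)$ be the value of $(f+c)(g+c)$ for the Hirschorn pair on $[m]$ with thresholds $h$ and $m+t-h$. For $h\in\{u-1,u\}$ and $h'=m+\tau-h$,
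$$\Phi(h)-\Phi(h+1)=\pi_h\pi_{h'}\big((1+M_h)M_{h'}-M_h(1+M_{h'})\big)=\pi_h\pi_{h'}(M_{h'}-M_h).$$
Since $\Phi$ is maximal at $u$, we get $M_u\le M_v$ and $M_{v+1}\le M_{u-1}$. By (9),
$$M_v\le\rho_v(1+M_{u-1})\le\rho_v\big(1+\rho_{u-1}(1+M_v)\big).$$
Now (10) gives $\theta_v\le T(v,u)$.

**Step 2: if $u\le x<y\le v$ and $x+y=m+\tau$, then $T(y,x)<T(x,y)$.**

We must show that
$$(1+\rho_{x-1})(1+1/\rho_x)<(1+\rho_{y-1})(1+1/\rho_y).\tag{11}$$
A direct calculation gives
$$\frac{\rho_{h-1}}{\rho_h}=\Big(1+\frac{m+1}{h(m-h)}\Big)\Big(1+\frac{n-m+1}{(k-h)(n-m-k+h)}\Big).$$
When $h$ changes from $x$ to $y$, the two denominators decrease by $(y-x)\tau$ and $(y-x)\tau'$ respectively. As $\tau+\tau'>0$,
$$\rho_{x-1}/\rho_x<\rho_{y-1}/\rho_y.\tag{12}$$
Also,
$$\rho_{x-1}\rho_y=\frac{m-y}{x}\cdot\frac{m-x+1}{y+1}\cdot\frac{k-y}{n-m-k+x}\cdot\frac{k-x+1}{n-m-k+y+1}\le1,$$
because the four denominators exceed their numerators by $\tau,\tau,\tau',\tau'$.

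Thus $\lambda=1/\rho_y$ is at least as large as both $\rho_{x-1}$ and $1/\rho_x$. Using $(\lambda-\rho_{x-1})(\lambda-1/\rho_x)\ge0$ and then (12), we obtain
$$\rho_{x-1}+\frac1{\rho_x}\le\lambda+\frac{\rho_{x-1}}{\lambda\rho_x}<\frac1{\rho_y}+\rho_{y-1}.$$
Adding (12) to this inequality proves (11).

**Step 3: the case $u<v$.**

We claim that for $x,y$ as in Step 2,
$$M_x\le M_y\quad\Longrightarrow\quad\theta_y\ge T(x,y).\tag{13}$$
By (9) and (10), the conclusion is equivalent to
$$M_y\ge\rho_x(1+M_{y-1}).\tag{14}$$
Assume $M_x\le M_y$ and use induction on $y-x$.

If $M_{x+1}\ge M_{y-1}$, then $M_y\ge M_x=\rho_x(1+M_{x+1})$ gives (14). This case always applies when $y-x\le2$.

Otherwise $y-x\ge3$ and $M_{x+1}<M_{y-1}$. Induction and Step 2 give
$$\theta_{y-1}\ge T(x+1,y-1)>T(y-1,x+1).$$
By (10), this means that $M_{y-1}>\rho_{y-1}\big(1+\rho_x(1+M_{y-1})\big)$. The left side equals $\rho_{y-1}(1+M_y)$, so (14) holds again. This proves (13).

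If $u<v$, then (13) and Step 1 give $T(u,v)\le\theta_v\le T(v,u)$. This contradicts Step 2.

**Step 4: the case $u=v$.**

Now $2u=m+\tau$, and the optimal value is $\pi_u^2M_u(1+M_u)$. Put
$$d_1=m-u,\qquad d_2=k-u,\qquad d_3=u=d_1+\tau,\qquad d_4=n-m-k+u=d_2+\tau'.$$
All four numbers are positive. Each of the families
$$\{A:|A\cap[m-1]|\ge u\},\qquad\{A:|A\cap[m+1]|\ge u+1\}$$
forms a Hirschorn pair with itself. Their densities are $\mathbb P(H>u)+z\pi_u$, with $z=d_1/(d_1+d_3)$ and $z=d_2/(d_2+d_4)$ respectively.

For both values of $z$, optimality gives $(M_u+z)^2\le M_u(1+M_u)$. This is equivalent to $\theta_u\ge z^2/(1-z)^2$. Taking the geometric mean of the two bounds,
$$\theta_u\ge\frac{d_1d_2}{d_3d_4}.$$
On the other hand, Step 1 and $d_1+d_2<d_3+d_4$ give
$$\theta_u\le T(u,u)=\frac{d_1d_2}{d_3d_4}\cdot\frac{d_3d_4+(d_1+1)(d_2+1)}{d_1d_2+(d_3+1)(d_4+1)}<\frac{d_1d_2}{d_3d_4}.$$
This contradiction completes the proof. ∎

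**Proof of Theorem 1.** Put $\omega=\mathrm{AK}(n,k,t)/\binom nk$. We may assume that both families are nonempty. The case $(n,t)=(2k,1)$ is the case $t=t'=1$. There Lemma 5 gives $fg\le1/4=\omega^2$.

In all other cases, Propositions 9 and 10 show that (2) is maximized by a Hirschorn pair with equal thresholds. Up to a permutation this is $(\mathcal A_r,\mathcal A_r)$ for some $r$, and by maximality $\mathcal A_r$ has density $\omega$. Since $(1-f)(1-g)\le(1-\sqrt{fg})^2$, we get
$$\Big(\frac{\sqrt{fg}}{1-\sqrt{fg}}\Big)^2\le\frac{fg}{(1-f)(1-g)}\le\Big(\frac\omega{1-\omega}\Big)^2 .$$
Hence $fg\le\omega^2$.

Suppose that equality holds. Then $(\mathcal F,\mathcal G)$ is $c^*$-optimal. By Proposition 10, it suffices to show that it is a Hirschorn pair. If $t,t'\ge2$, this is Theorem 2.

Otherwise, by duality, we may assume that $t=1$ and $n>2k$. By Propositions 9 and 10, shifting turns the pair into two copies of a largest intersecting family. By the uniqueness part of the Erdős–Ko–Rado theorem, this family is a star. Repeated use of Lemma 6 with $|S|=1$ finishes the proof. ∎

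## 6. Proof of Theorem 3

Put
$$L=-\log\frac N{\binom na\binom nb},\qquad \widehat L=-\log\frac{\widehat N}{\binom na\binom nb},$$
so that $0\le L\le\widehat L$.

**Lemma 11.** *Let $t,t'\ge2$, and suppose that some shifted $0$-optimal pair is not a Hirschorn pair. Then, with $d=\min(\tau,\tau')$,*
$$\widehat L\le2+\frac{d+1}{2d}\,L .$$

*Proof.* Use the notation of Section 3 with $c=0$. By (4), $\Delta\ge d\ge1$. By Lemmas 7 and 8,
$$\mathbb E[H\mid\mathbf A\in\mathcal F]\ge\mathbb EH+\Delta,\qquad \mathbb E[K\mid\mathbf B\in\mathcal G]\ge\mathbb EK+\Delta.\tag{15}$$

Define $I_H(h)=-\log\mathbb P(H\ge h)$ for integers $h\le\max H$, and extend it to real arguments by linear interpolation. The hypergeometric distribution is log-concave, and hence so is its tail. Thus $I_H$ is convex and nondecreasing. Define $I_K$ likewise.

For $z\ge0$ we have $\mathbb P(I_H(H)\ge z)\le e^{-z}$. So, for every event $E$ of probability $\varepsilon>0$, Jensen's inequality gives
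$$I_H(\mathbb E[H\mid E])\le\mathbb E[I_H(H)\mid E]\le\int_0^\infty\min(1,e^{-z}/\varepsilon)\,dz=1+\log(1/\varepsilon).\tag{16}$$
The same holds for $K$.

By (15), the convex function
$$\Psi(z)=I_H(\mathbb EH+z)+I_K(\mathbb EK+z)$$
is defined on $[0,\Delta]$. Applying (16) to the sure event gives $\Psi(0)\le2$. Applying it to the events in (15) gives $\Psi(\Delta)\le2+L$. Therefore, at $z_0=(\Delta+1)/2\le\Delta$,
$$\Psi(z_0)\le2+\frac{\Delta+1}{2\Delta}L\le2+\frac{d+1}{2d}L .$$

The numbers $x=\mathbb EH+z_0$ and $y=\mathbb EK+z_0$ satisfy $x+y=s+t$. Hence $\Psi(z_0)$ is a convex combination of
$$I_H(\lfloor x\rfloor)+I_K(\lceil y\rceil)\qquad\text{and}\qquad I_H(\lceil x\rceil)+I_K(\lfloor y\rfloor).$$
Each of these is minus the logarithm of the product of the densities of a Hirschorn pair. So $\Psi(z_0)\ge\widehat L$. ∎

**Proof of Theorem 3(a).** Suppose first that $t,t'\ge2$. Then either $N=\widehat N$, or Lemma 11 gives $\widehat L\le2+L$. In both cases $N\le e^2\widehat N$.

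By duality, it remains to treat $t=1$, where $n\ge a+b$. We use Hilton's form of the Kruskal–Katona theorem (see [7]): if two uniform families are cross-intersecting, then so are the initial segments of the lexicographic order of the same sizes. So let $\mathcal F,\mathcal G$ be initial segments attaining $N$.

If $\mathcal F$ has a member avoiding $1$, then it contains every $a$-set containing $1$, and so every member of $\mathcal G$ contains $1$. By symmetry, we may therefore assume that every member of $\mathcal G$ contains $1$. Let $w\ge1$ be maximal such that every member of $\mathcal G$ contains $[w]$.

Either $w=b$, or $\mathcal G$ includes all $b$-sets containing $[w+1]$. In both cases every member of $\mathcal F$ meets $[w+1]$. At most twice as many $a$-sets meet $[w+1]$ as meet $[w]$. Comparing with the Hirschorn pair on $[w]$ with thresholds $1$ and $w$ gives $N\le2\widehat N$. ∎

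**Proof of Theorem 3(b).** The hypotheses say that $d\ge2$ and $\widehat L>8$. If some shifted $0$-optimal pair were not a Hirschorn pair, Lemma 11 would give $\widehat L\le2+\frac34\widehat L$, that is, $\widehat L\le8$. So all shifted $0$-optimal pairs are Hirschorn pairs. By Lemma 6, so are all $0$-optimal pairs.

Now suppose that $tt'>4n$. Since $t,t'\le n$, both exceed $4$. Consider a Hirschorn pair of nonempty families on a set of size $s$, with thresholds $i,j$. Put
$$s_0=\min(s,n-s)\ge1,\qquad x=i-\frac{as}n,\qquad y=j-\frac{bs}n.$$
Then $x+y=(t(n-s)+t's)/n>0$, and
$$(x+y)^2\ge\frac{4tt's(n-s)}{n^2}\ge\frac{2tt's_0}n .$$
Write $x_+=\max(x,0)$. Hoeffding's inequality for sampling without replacement [10] gives $f\le\exp(-2x_+^2/s_0)$ and $g\le\exp(-2y_+^2/s_0)$. Hence
$$fg\le\exp\big(-(x+y)^2/s_0\big)\le\exp(-2tt'/n)<e^{-8},$$
as required. ∎

## 7. Proof of Corollary 4

Both reductions are standard.

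(a) By continuity, assume that $p$ lies in the interior of the given interval. For large $m$, put $k=\lfloor pm\rfloor$ and consider
$$\Big\{A\in\binom{[m]}k:A\cap[n]\in\mathcal F\Big\},\qquad\Big\{B\in\binom{[m]}k:B\cap[n]\in\mathcal G\Big\}.$$
These families are cross-$t$-intersecting, and their densities tend to $\mu_p(\mathcal F)$ and $\mu_p(\mathcal G)$ as $m\to\infty$. By (1), $\mathrm{AK}(m,k,t)/\binom mk\to W_r(p)$. Now apply Theorem 1.

(b) Fix a position and a symbol other than $1$. In each word of each family, replace that symbol in that position by $1$, unless the resulting word is already in the family. This preserves the sizes.

It also preserves the agreement condition. Indeed, two words can lose an agreement only if both had the chosen symbol there and exactly one was changed. The changed version of the other word then already belonged to its family, so the new number of agreements already occurred between the original families.

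After finitely many such operations, both families are closed under replacing entries by $1$. Any $x\in\mathcal F$ and $y\in\mathcal G$ then have at least $t$ common $1$'s. To see this, replace by $1$ every entry of $x$ that agrees with $y$, and compare the resulting word with $y$.

Thus the sets of positions of $1$'s form two cross-$t$-intersecting families. Their $\mu_{1/q}$-measures are at least $|\mathcal F|/q^n$ and $|\mathcal G|/q^n$. The choice of $r$ places $p=1/q$ in the interval of part (a), which gives the bound.

For sharpness, let both families consist of all sets with at least $t+r$ elements in $[t+2r]$, or of all words with at least $t+r$ ones in the first $t+2r$ positions. ∎

## References

1. R. Ahlswede and L. H. Khachatrian, The complete intersection theorem for systems of finite sets, *European J. Combin.* 18 (1997), 125–136.
2. J. Bao and L. Ji, The maximum product of sizes of cross-$t$-intersecting families, arXiv:2510.11724.
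3. J. Bao, L. Ji and Q. Xiang, Proof of a conjecture of Tokushige on cross-2-intersecting families, arXiv:2612.11128.
4. P. Borg, The maximum product of sizes of cross-$t$-intersecting uniform families, arXiv:1312.3255.
5. G. P. Bulgakov, A. Kozachinskiy and M. N. Vyalyi, Uniform cross-$t$-intersecting families: proving Hirschorn's conjecture up to polynomial factor, arXiv:2102.10277.
6. D. Christofides, D. Ellis and P. Keevash, An approximate isoperimetric inequality for $r$-sets, arXiv:1203.3699.
7. P. Frankl and A. Kupavskii, A size-sensitive inequality for cross-intersecting families, *European J. Combin.* 62 (2017), 263–271.
8. P. Frankl, S. J. Lee, M. Siggers and N. Tokushige, An Erdős–Ko–Rado theorem for cross $t$-intersecting families, *J. Combin. Theory Ser. A* 128 (2014), 207–249.
9. J. Hirschorn, Asymptotic upper bounds on the shades of $t$-intersecting families, arXiv:0808.1434.
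10. W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963), 13–30.
11. S. J. Lee, M. Siggers and N. Tokushige, Towards extending the Ahlswede–Khachatrian theorem to cross $t$-intersecting families, arXiv:1509.02249.
12. S. J. Lee, M. Siggers and N. Tokushige, AK-type stability theorems on cross $t$-intersecting families, arXiv:1807.02252.
13. M. Matsumoto and N. Tokushige, The exact bound in the Erdős–Ko–Rado theorem for cross-intersecting families, *J. Combin. Theory Ser. A* 52 (1989), 90–97.
14. L. Pyber, A new generalization of the Erdős–Ko–Rado theorem, *J. Combin. Theory Ser. A* 43 (1986), 85–90.
15. H. Tanaka and N. Tokushige, A semidefinite programming approach to cross 2-intersecting families, arXiv:2503.14844.
16. N. Tokushige, The eigenvalue method for cross $t$-intersecting families, *J. Algebraic Combin.* 38 (2013), 653–662.
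17. Y. Wu and L. Feng, A complete solution to the Tokushige measure conjecture and its stability, arXiv:2608.29512.
18. Z. Xiang and H. Zhang, Sizes of cross-intersecting families, arXiv:2610.38328.
19. H. Zhang and B. Wu, On a conjecture of Tokushige for cross-$t$-intersecting families, arXiv:2410.22792.
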